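\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}

\title{The range of the Le Calvez--Yoccoz property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A map or flow has the Le Calvez--Yoccoz property if the complement of a proper compact invariant set is never minimal. Cristofaro-Gardiner and Prasad proved it for monotone area-preserving surface diffeomorphisms and for three-dimensional Reeb flows with torsion Chern class. We determine exactly which Hamiltonian isotopy classes force the property in genus at least two. Dropping both smoothness and area preservation, we also determine exactly which mapping classes force it.

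In dimension three, we prove the property for every stable Hamiltonian flow without an irrational Seifert piece. For this we show, in every dimension, that the compactness theorem for low-action holomorphic curves holds with no bound on their topology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

A nonempty invariant set of a homeomorphism or flow is \emph{minimal} if the full orbit of each of its points is dense in it. We say that a system has the \emph{Le Calvez--Yoccoz property} if it has no minimal open set. On a closed manifold, this says that no proper compact invariant set has minimal complement. The name comes from \cite{LCY97}, where, extending work of Handel \cite{Ha92}, it is shown that a finitely punctured sphere has no minimal homeomorphism.

Cristofaro-Gardiner and Prasad \cite[Theorems 1 and 2]{CGP} proved the property for monotone area-preserving diffeomorphisms of closed surfaces, and for Reeb flows on closed three-manifolds with torsion Chern class. Some hypothesis is needed, as translations of the torus show, and in \cite[\S1.3.3]{CGP} they ask how far theirs can be weakened. For surfaces we find the exact answer.

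Throughout, surfaces are connected and oriented, and their homeomorphisms preserve orientation.

\subsubsection{Surface maps}

Let $\phi$ be a homeomorphism of a surface $\Sigma$ with $\chi(\Sigma)<0$. A \emph{periodic piece} of $\phi$ is a compact subsurface $F\subseteq\Sigma$, with a homeomorphism $\psi$ isotopic to $\phi$ and an integer $m\geq1$, such that $F,\psi(F),\dots,\psi^{m-1}(F)$ are disjoint and $\psi^m$ restricts to a finite order homeomorphism of $F$. The piece is \emph{nonplanar} if $F/\psi^m$ has positive genus.

Suppose that $\phi$ preserves area, and choose $n\ge 1$ with $\psi^n|_F=\mathrm{id}$. For a smooth loop $\gamma\subset F$, take the signed area swept out by a homotopy from $\gamma$ to $\phi^n(\gamma)$. It is independent of the homotopy, since maps $\bT^2\to\Sigma$ have degree zero. This defines the \emph{flux} homomorphism $\xi:H_1(F;\bZ)\to\bR$. The piece is \emph{irrational} if $\xi$ has dense image. For a diffeomorphism, the values of $\xi$ are integrals over tori of the natural two-form $\omega_\phi$ on the mapping torus. They depend only on the Hamiltonian isotopy class.

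\begin{thm}\label{thm:area}
Let $\Sigma$ be a closed surface of genus at least two, with an area form.
\begin{enumerate}[(a)]
\item An area-preserving homeomorphism with no nonplanar irrational periodic piece has the Le Calvez--Yoccoz property.
\item An area-preserving diffeomorphism with such a piece is Hamiltonian isotopic to a diffeomorphism that has a minimal open set $W\neq\Sigma$.
\end{enumerate}
\end{thm}

The theorem of Le Calvez and Yoccoz assumes no invariant measure. Our second result extends it to every genus in the same generality.

\begin{thm}\label{thm:top}
Let $\mathcal C$ be a mapping class of a closed surface $\Sigma$. All homeomorphisms in $\mathcal C$ have the Le Calvez--Yoccoz property if and only if one of the following holds:
\begin{enumerate}[(a)]
\item $\Sigma$ is a sphere;
\item $\Sigma$ is a torus and $\mathcal C\in SL_2(\bZ)$ has trace different from $2$;
\item $\Sigma$ has genus at least two and $\mathcal C$ has no nonplanar periodic piece.
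\end{enumerate}
\end{thm}

Monotonicity requires $[\omega_\phi]$ to be a multiple of a rational class, so a monotone map has no irrational piece. Here are some cases beyond the rational classes, in genus at least two.
\begin{itemize}
\item A Hamiltonian class of maps isotopic to the identity forces the property if and only if its flux is a \emph{real} multiple of an integral class.
\item Every homeomorphism isotopic to a pseudo-Anosov map has the property.
\item So does every homeomorphism isotopic to a product of nonzero powers of the Dehn twists about all curves of a pants decomposition.
\end{itemize}

\subsubsection{Stable Hamiltonian flows}

A \emph{framed Hamiltonian structure} on a closed oriented manifold $Y^{2n+1}$ is a pair $\eta=(\lambda,\omega)$, where $\lambda$ is a one-form, $\omega$ is a closed two-form, and $\lambda\wedge\omega^n>0$. Its flow $\varphi^t$ is generated by the vector field $R_\eta\in\ker\omega$ with $\lambda(R_\eta)=1$. It is \emph{stable} if $R_\eta\in\ker d\lambda$. Contact forms and symplectic mapping tori give stable structures.

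\begin{thm}\label{thm:shs}
Let $(\lambda,\omega)$ be a stable Hamiltonian structure on a closed connected three-manifold $Y$. Its flow has the Le Calvez--Yoccoz property unless $Y$ contains a compact Seifert fibered three-manifold $M$, with base of positive genus, such that the integrals of $\omega$ over maps $\bT^2\to M$ generate a dense subgroup of $\bR$.
\end{thm}

No such $M$ exists if $[\omega]$ is a multiple of a rational class, or if $Y$ is hyperbolic. By Theorem~\ref{thm:area}(b), the exception cannot be removed. Nor can stability, since horocycle flows are minimal and have exact $\omega$.

\begin{cor}\label{cor:dense}
Whenever Theorem~\ref{thm:area}, \ref{thm:top} or \ref{thm:shs} gives the Le Calvez--Yoccoz property, the nowhere dense compact invariant sets have dense union.
\end{cor}

\subsubsection{Low-action curves of arbitrary topology}

Let $\eta$ be any framed Hamiltonian structure, in any dimension. An almost-complex structure $J$ on $\bR\times Y$ is \emph{$\eta$-adapted} if it is translation invariant, sends $\partial_a$ to $R_\eta$, and restricts to an $\omega$-compatible structure on $\ker\lambda$. A \emph{curve} is a proper nonconstant $J$-holomorphic map $u:C\to\bR\times Y$ from a Riemann surface without boundary. We allow $C$ to have infinite genus and infinitely many ends. The action and level sets of $u$ are
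\[
\cA(u)=\int_Cu^*\omega,\qquad L_a=\{y\in Y:(a,y)\in u(C)\}.
\]
As in \cite{CGP}, a constant is \emph{stable} if the same value works for all data $C^\infty$-close to $(\eta,J)$. Fix a Riemannian metric on $Y$, and write $d_H$ for the Hausdorff distance.

\begin{thm}\label{thm:curves}
For every $\epsilon>0$ there is a stable constant $\hbar>0$ with the following property. If a curve has $\cA(u)\leq\hbar$, then all its level sets are nonempty, and
\[
d_H\big(\varphi^t(L_a),L_b\big)\leq\epsilon\qquad\text{whenever } |a-b|\leq1,\ |t|\leq1.
\]
\end{thm}

In particular, if $(\eta_k,J_k)\to(\eta,J)$ and $\cA(u_k)\to0$, then every Hausdorff limit of translated slices of height two has the form $(-1,1)\times\Lambda$, with $\Lambda$ nonempty, compact and invariant. This is \cite[Theorem 4]{CGP} without its hypothesis $\inf_k\chi(C_k)>-\infty$. The removal of that hypothesis is proposed in \cite[\S1.3.3]{CGP}.

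\subsection{The crossing energy theorem}

The crossing energy bound of Ginzburg and G\"urel \cite{GG14} was extended to symplectizations in \cite[Theorem 5]{CGP}, with a constant that depends on $\chi(C)$. This dependence is unnecessary.

\begin{thm}\label{thm:crossing}
Let $N\subset Y$ be a compact set whose maximal invariant subset lies in $\Int N$. There is a stable constant $c>0$ such that every curve with $L_a\subset N$ and $L_b\not\subset N$ for some $a,b$ has $\cA(u)\geq c$.
\end{thm}

\subsection{Further remarks}

\subsubsection{Earlier work}

Theorems~\ref{thm:area} and \ref{thm:top} are proved by surface topology. We compactify a minimal open set by its ends, and apply theorems of Le Calvez \cite{LC06,LC22} and Guih\'eneuf--Le Calvez--Passeggi \cite{GLP25} on maps with bounded periods. The difficulty is that the ends may form a Cantor set with complicated dynamics. The main new step, Proposition~\ref{prop:periods}, shows that the periodic ends always have bounded period.

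That step uses Birkhoff's stable and unstable continua, as does \cite{Ha92}. For smooth saddles, constraints arising from the absence of homoclinic points appear in work of Le Calvez and Sambarino \cite{LCS}. Proposition~\ref{prop:index} is the Conley index argument of Franks \cite{Fr99}, see also Salazar \cite{Sa06}; the case of the sphere is essentially theirs.

The proof of \cite[Theorem 4]{CGP} builds on the area bounds of Fish and Hofer \cite{FH23}. We use Green's functions instead, together with Topping's proof \cite{To97} of Wente's inequality. Our use of embedded contact homology follows \cite[\S\S2--3]{CGP}. For related work on energy surfaces in $\bR^4$ and on Hamiltonian diffeomorphisms, see \cite{Pr} and \cite{AS26}.

\subsubsection{Local maximality}

For monotone diffeomorphisms, \cite[Theorem 6]{CGP} gives a finer conclusion: no proper compact invariant set containing all periodic points is locally maximal. We do not prove this refinement in the range of Theorem~\ref{thm:area}. Our Lemma~\ref{lem:cell} uses minimality in an essential way.

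\subsection{Outline of article}

\S\ref{sec:main} deduces the dynamical results from Theorem~\ref{thm:curves} and two propositions on minimal homeomorphisms, and constructs the examples. \S\ref{sec:ends} proves the two propositions. \S\ref{sec:curves} proves Theorem~\ref{thm:curves} and is independent of the other sections.

\section{Proofs of main dynamical results}\label{sec:main}

\subsection{Minimal homeomorphisms and bounded periods}

In the next two propositions, $f$ is a homeomorphism of a closed surface $S$, and $E\subset S$ is a totally disconnected compact invariant set, possibly empty, such that $S\setminus E$ is minimal. All periodic points then lie in $E$. A dense orbit visits every nonempty open set infinitely often, so $f$ is nonwandering, and hence so are its iterates.

\begin{prop}\label{prop:index}
The action of $f$ on $H_1(S;\bR)$ has the eigenvalue $1$. In particular, $S$ has positive genus.
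\end{prop}

\begin{prop}\label{prop:periods}
The least periods of the periodic points of $f$ are bounded.
\end{prop}

We combine these with known results. Call an area-preserving torus homeomorphism of trace $2$ \emph{rational} if the rotation vector of the normalized area is rational. In a Dehn twist class, the vertical rotation number replaces the rotation vector.

\begin{prop}[\cite{LC22,LC06,GLP25}]\label{prop:known}
Let $f$ be a nonwandering homeomorphism of a closed surface $S$ of positive genus, whose periodic points have bounded period.
\begin{enumerate}[(a)]
\item If $f$ has no periodic point, then $S$ is a torus and $f$ has trace $2$. If $f$ also preserves area, it is not rational.
\item Otherwise, some iterate $f^q$ fixes every periodic point and is isotopic to the identity relative to its fixed point set.
\item In case (b), if $f^q\neq\mathrm{id}$, then an invariant probability measure of full support has rotation vector, for this isotopy, outside $\bR\cdot H_1(S;\bZ)$.
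\end{enumerate}
\end{prop}

Parts (a) and (b) are \cite[Theorems 1.2 and 1.3]{LC22}. In genus at least two, (c) follows from the main theorem of \cite{GLP25}, which would otherwise give unbounded periods. On the torus, \cite[Theorem 1.2]{LC22} shows that the rotation vector is zero or has irrational slope. Zero is excluded by \cite{LC06}: a nontrivial Hamiltonian homeomorphism in positive genus has unbounded periods.

\subsection{The periodic piece of a minimal open set}

We allow punctures in the next statement for use in Theorem~\ref{thm:shs}.

\begin{prop}\label{prop:structure}
Let $\Sigma$ be a closed surface with a finite, possibly empty, set removed. Let $\phi$ be a homeomorphism of $\Sigma$ with a minimal open set $W$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\Sigma$ is a torus and $\phi$ has trace $2$. If $\phi$ preserves area, it is not rational.
\item $\chi(\Sigma)<0$ and $\phi$ has a nonplanar periodic piece. If $\phi$ preserves an area form of finite total area, this piece is irrational.
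\end{enumerate}
\end{prop}

\begin{proof}
\step1 We pass to a closed surface. An orbit in $W$ visits each component of $W$ infinitely often. So there are finitely many components, say $m$, permuted cyclically, and $\phi^m$ is minimal on each. Fix one, $W_0$. Let $V$ be its filling, the union of $W_0$ with all closed discs in $\Sigma$ whose boundary lies in $W_0$. The set $V$ is open, connected and $\phi^m$-invariant. It is $\pi_1$-injective in $\Sigma$, hence of finite type.

Each component of $V\setminus W_0$ is a continuum inside a disc. It does not separate that disc, because $W_0$ is connected. By Moore's theorem \cite[\S25]{Da86}, collapsing these components to points gives a surface of the same type as $V$, and the quotient map is a homotopy equivalence. Write it as
\[
\pi:V\to S\setminus P,
\]
with $S$ closed and $P$ finite. Then $\phi^m$ induces a homeomorphism $f$ of $S$, and $E=S\setminus\pi(W_0)$ is totally disconnected with minimal complement. Propositions~\ref{prop:index}--\ref{prop:known} therefore apply to $f$.

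In particular, $W_0$ has positive genus, so no component of $W$ lies in a disc. It follows that $V,\phi(V),\dots,\phi^{m-1}(V)$ are disjoint.

\step2 Suppose that $V$ is a torus. Then $V=\Sigma$ and $m=1$, and $\phi$ has trace $2$ by Proposition~\ref{prop:index}. Assume that $\phi$ preserves area. If $f$ has no periodic point, neither does $\phi$, and Proposition~\ref{prop:known}(a) gives (i). Otherwise $\phi_*$ has finite order and trace $2$, so it is the identity. Proposition~\ref{prop:known}(c), applied to the image of the normalized area under $\pi$, again gives (i).

\step3 In the remaining case $\chi(V)<0$, so $\chi(\Sigma)<0$. Either $P\neq\emptyset$ or $S$ has genus at least two, so $f$ has a periodic point. The points of $P$ are periodic. By Proposition~\ref{prop:known}(b), some $f^q$ is isotopic to the identity on $S\setminus P$. Hence $\phi^{mq}|_V$ is homotopic, and so isotopic, to the identity of $V$.

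By Nielsen realization for cyclic groups \cite[Chapter 7]{FM12}, $\phi^m|_V$ is isotopic to a finite order map $\tau$. Let $F$ be a $\tau$-invariant compact core of $V$. Isotopy extension gives a map $h$, isotopic to the identity with compact support in $V$, such that $h\phi^m|_F=\tau|_F$. Then $(F,h\phi,m)$ is a periodic piece. After its boundary is capped off, $F/\tau$ has first homology equal to the fixed space of $f_*$ in $H_1(S;\bR)$. So the piece is nonplanar by Proposition~\ref{prop:index}.

\step4 Suppose that $\phi$ preserves a finite area. Let $\mu$ be the image under $\pi$ of the normalized area of $V$, and let $\rho$ be its rotation vector for $f^q$. Smooth simple loops $\gamma\subset W_0$ generate $H_1(V)=H_1(F)$, which surjects onto $H_1(S)$. Compute the flux of $\gamma$ by a homotopy in $V$, and project this homotopy by $\pi$. Since $\chi(S\setminus P)<0$, the projection sweeps out the same $\mu$-measure as the isotopy from the identity to $f^q$. By the usual duality between flux and rotation vectors,
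\[
\xi(\gamma)=\pm\operatorname{area}(V)\,\big([\pi\gamma]\cdot\rho\big).
\]
The measure $\mu$ has full support, so $\rho\notin\bR\cdot H_1(S;\bZ)$ by Proposition~\ref{prop:known}(c). Thus $\xi$ has dense image.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:area} and \ref{thm:top}}

Proposition~\ref{prop:structure} proves Theorem~\ref{thm:area}(a) and the ``if'' part of Theorem~\ref{thm:top}. The examples are built from linear torus flows with stopping points, a classical construction.

\begin{proof}[Proof of Theorem~\ref{thm:area}(b)]
Let $(F,\psi,m)$ be a nonplanar irrational piece, which we may take to be smooth. Fix $n$ with $\psi^n|_F=\mathrm{id}$, and let $\xi$ be the flux.

\step1 We reduce to genus one. The class $\xi$ is $\psi^m$-invariant, so it is pulled back from a real class $\xi_0$ on $F/\psi^m$. This surface has positive genus, so its first homology is generated by nonseparating simple loops. Choose one, $a$, with $\xi_0(a)\neq0$. The homology is also generated by $a$ and the simple loops that cross $a$ exactly once. So one such loop $b$ has $\xi_0(b)/\xi_0(a)\notin\mathbb Q$.

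Let $T\subset\Int F$ be a component of the preimage of a regular neighborhood of $a\cup b$ that avoids the branch points. Let $k\geq1$ be least with $\psi^k(T)=T$. The sets $T_i=\psi^i(T)$, $0\leq i<k$, are disjoint. A cyclic cover of a one-holed torus extends to an unbranched cover of the torus. Hence we may identify $\psi^k|_T$ with a finite order translation $\tau$ of $\bT^2$, and $T$ with the complement of the $\tau$-orbit of an open disc. Then $\xi|_T=n[\theta_0]$, where $\theta_0$ is a linear one-form of irrational slope.

\step2 We build a model on $T$. Enlarge the removed discs slightly to closed discs, and let $W_0\subset T$ be their complement. Choose a smooth $\tau$-equivariant map $\kappa:\bT^2\to\bT^2$, homotopic to the identity, which collapses each closed disc to a point and maps $W_0$ diffeomorphically onto the complement of these points. The form $\theta=\kappa^*\theta_0$ is closed and $\tau$-invariant, and vanishes near $\partial T$. Let $g^t$ be the flow dual to $\theta$ under $dx\wedge dy$. No two of the collapsed points lie on a line of irrational slope. So the orbits in $W_0$ correspond to lines and half-lines, and the flow is minimal on $W_0$.

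We claim that the map $g^t$ is minimal on $W_0$ for all but countably many $t>0$. Some compact subset of $W_0$ meets every orbit of $g^t$. By Zorn's lemma, $g^t$ has a minimal set $Z$ which is closed in $W_0$. The sets $g^s(Z)$, $0\leq s\leq t$, are equal or disjoint. Their union is closed and flow-invariant, so it is $W_0$. If $Z\neq W_0$, the stabilizer of $Z$ is a group $r\bZ$ containing $t$, and we obtain a continuous map $e:W_0\to\bR/\bZ$ with $e\circ g^s=e+s/r$. The homotopy class of $e$ determines $r$. Otherwise a difference of two such maps would lift to a real function that grows linearly along orbits, contradicting recurrence. There are countably many homotopy classes, so the claim follows.

Fix a small $s>0$ such that $g^{n/s}$ is minimal on $W_0$.

\step3 We arrange that $\psi$ preserves the given area form $\omega$, and that $\omega|_T=s\,dx\wedge dy$. Choose an area form with the same total area as $\omega$, equal to $\psi^i_*(s\,dx\wedge dy)$ near each $T_i$, and giving equal areas to all components of $\Sigma\setminus\bigcup T_i$. By Moser's theorem, $\psi$ can be isotoped away from $\bigcup T_i$ to preserve this form. Now conjugate by a diffeomorphism, isotopic to the identity, that carries this form to $\omega$.

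\step4 We match the Hamiltonian class. Area-preserving diffeomorphisms isotopic to the identity are classified up to Hamiltonian isotopy by their flux in $H^1(\Sigma;\bR)$; see \cite[Chapter 10]{MS17}. Let $\beta$ be the flux of $\psi^{-1}\phi$, and set
\[
\bar\beta=\frac1n\sum_{i=0}^{n-1}(\psi^i)^*\beta.
\]
The flux of $\psi^{-n}\phi^n$ is $n\bar\beta$, so $\bar\beta|_T=[\theta]$. Also, the restriction of $\bar\beta$ to $\bigcup T_i$ is $\psi$-invariant. Thus $\bar\beta$ has a closed representative equal to $\psi^i_*\theta$ on each $T_i$. Let $G$ be the time-one map of its $\omega$-dual flow.

On $\bigcup T_i$ the maps $G$ and $\psi$ commute. So $(\psi G)^n=g^{n/s}$ on $W_0$, and $\bigcup_i\psi^i(W_0)\neq\Sigma$ is a minimal open set of $\psi G$.

Conjugating $\phi$ by a map of flux $\alpha$ changes $\beta$ by $\psi^*\alpha-\alpha$. Since $\bar\beta-\beta$ lies in the image of $\psi^*-1$, the map $\psi G$ is Hamiltonian isotopic to an area-preserving conjugate of $\phi$. Conjugating back completes the proof.
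\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:top}]
Given a nonplanar piece, repeat Steps 1--3 with any $a,b$ crossing once and any $\theta_0$ of irrational slope. Extend the forms $\psi^i_*\theta$ by zero, and define $G$ as above. Then $\psi G$ lies in $\mathcal C$ and has a minimal open set. A torus class of trace $2$ contains, in suitable linear coordinates, a minimal map $(x,y)\mapsto(x+ky+a,\,y+b)$, where $1,a,b$ are rationally independent.
\end{proof}

\subsection{Proofs of the other dynamical results}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Suppose not. Then there are data converging to $(\eta,J)$, and curves $u_k$ with $\cA(u_k)\to0$, such that $L_{a_k}\subset N$ and $L_{b_k}\not\subset N$. By subdividing the interval between $a_k$ and $b_k$, we may assume that $|a_k-b_k|\leq1$. By Theorem~\ref{thm:curves}, along a subsequence $L_{a_k}$ and $L_{b_k}$ converge to the same compact invariant set. It lies in $N$, hence in $\Int N$. So $L_{b_k}\subset N$ for large $k$, a contradiction.
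\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shs}]
Let $W$ be a minimal open set. It is connected. We use the structure theorem of Cieliebak and Volkov \cite{CV15}, as stated in \cite[\S2.1]{CR}. It covers $Y$ by regions foliated by invariant tori, and by the interior of a compact invariant submanifold. On each component of this submanifold, either $\lambda$ is a contact form or the flow has a compact global section. Orbits on invariant tori are nowhere dense, so $W$ lies in the interior of one component $Y_0$.

\step1 Suppose that $Y_0$ has a global section, which we take to be connected. Apply Proposition~\ref{prop:structure} to the return map $\phi$ on its interior. In case (i), take $M=Y$, which is a circle bundle over a torus. The area of the section and the integral of $\omega$ over some other torus then have irrational ratio. In case (ii), let $M\subset Y_0$ be the mapping torus of $\psi^m|_F$. It is Seifert fibered over $F/\psi^m$, and the values of the flux are integrals of $\omega$ over tori in $M$.

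\step2 We rule out the case that $\lambda$ is contact on $Y_0$. By the relative existence theorem for contact structures \cite[Theorem 1.1]{BEM15}, due to Eliashberg in dimension three, $\lambda|_{Y_0}$ extends to a contact form on $Y$. So we may assume that $W$ is a minimal open set for the Reeb flow of a contact form $\lambda$ on $Y$. Take an open ball $B$ with $\overline B\subset W$. Let $c$ be the constant of Theorem~\ref{thm:crossing} for $N=Y\setminus B$ and some adapted $J$.

We use the following facts about embedded contact homology, reviewed in \cite[\S3.1]{CGP}. Since $c_1(\ker\lambda)$ is divisible by two, there is a $U$-tower $\{\sigma_k\}$. Its spectral invariants $c_{\sigma_k}$ are continuous in the contact form, and $c_{\sigma_k}(\lambda)=O(\sqrt k)$ by \cite{CGHR15}. For a nondegenerate form $\lambda'$ with the same kernel, a generic $J'$, and a point $z$ on no closed orbit, there is a generator $\alpha$ of action at most $c_{\sigma_k}(\lambda')$ with $U_{J',z}^k\alpha\neq0$ \cite[Lemma 3.1]{CGP}. This gives $k$ holomorphic currents through $(0,z)$. Their total action, and the periods of their asymptotic orbits, are at most $c_{\sigma_k}(\lambda')$.

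Choose $k$ so that $T=c_{\sigma_k}(\lambda)+1$ satisfies $T/k<c$. No closed orbit of $\lambda$ meets $\overline B$. So for $\lambda'$ sufficiently $C^\infty$-close to $\lambda$, no closed orbit of period at most $T$ meets $\overline B$, and $c_{\sigma_k}(\lambda')\leq T$. Take $z\in B$ and $J'$ close to $J$. One of the $k$ currents contains a curve through $(0,z)$ of action less than $c$. This curve has $L_a\subset N$ for large $a$, and $L_0\not\subset N$. This contradicts Theorem~\ref{thm:crossing}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $W$ be the complement of the closure of that union, and suppose that $W\neq\emptyset$. The boundary of an orbit closure is compact, invariant and nowhere dense, so it misses $W$. Thus every orbit closure in $W$ is open. If $y$ lies in the orbit closure of $x$ in $W$, then the orbit closure of $y$, being open, contains a point of the orbit of $x$. So the two closures agree, and they form a minimal open set.
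\end{proof}

\section{The ends of a minimal homeomorphism}\label{sec:ends}

Throughout this section, $(S,f,E)$ is as in Propositions~\ref{prop:index} and \ref{prop:periods}.

\subsection{Proof of Proposition~\ref{prop:index}}

Assume first that $E\neq\emptyset$. It is an isolated invariant set. By \cite[\S3]{FR00}, it has a \emph{filtration pair} $(N,L)$, a triangulable pair of compact two-manifolds with $N\neq S$. This means that $\overline{N\setminus L}$ isolates $E$, that $L$ is a neighborhood in $N$ of $\{x\in N:f(x)\notin\Int N\}$, and that $f(L)$ misses $\overline{N\setminus L}$. The map $f$ induces a continuous self-map of $N/L$, constant near the base point. Let $A_i$ be its action on $H_i(N,L;\bR)$. All periodic points lie in $E$, so the Lefschetz--Hopf theorem, applied on $S$ and on $N/L$, gives
\[
2-\tr\big(f^n_*|H_1(S;\bR)\big)=\tr A_0^n-\tr A_1^n+\tr A_2^n\qquad(n\geq1).
\]

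A basis of $H_0(N,L)$ is given by the components of $N$ that miss $L$. If $A_0$ is not nilpotent, one of them is mapped into its own interior by an iterate of $f$. A basis of $H_2(N,L)$ is given by the components $O$ of $N\setminus L$ with $\partial O\subset L$. The entry of $A_2$ from $O$ to $O'$ vanishes unless $\overline{O'}\subset f(O)$. So if $A_2$ is not nilpotent, then $\overline O\subset f^k(O)$ for some $O$ and $k\geq1$. Both situations produce wandering points.

Hence $\tr f_*^n=2+\tr A_1^n$ for all $n\geq1$. If $E=\emptyset$, this holds with $A_1=0$. Traces of powers determine the nonzero eigenvalues with multiplicity, so $1$ is an eigenvalue of $f_*$. \qed

\subsection{Stable and unstable continua}

To prove Proposition~\ref{prop:periods}, we may assume that $f$ has at least three periodic orbits. We use the boundary bumping theorem: if $Z$ is a proper subset of a continuum, the closure of each component of $Z$ meets the boundary of $Z$.

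Fix a compact neighborhood $N\neq S$ of $E$. For $k\in\bZ$, set
\[
A^s_k=\bigcap_{i\geq k}f^{-i}(N),\qquad A^u_k=\bigcap_{i\geq k}f^{i}(N).
\]
These compact sets increase with $k$, and $f(A^s_k)=A^s_{k-1}$, $f(A^u_k)=A^u_{k+1}$. Every orbit outside $E$ leaves $N$ infinitely often. Hence both families shrink to $E$ as $k\to-\infty$, and
\begin{equation}\label{eq:nohom}
A^s_k\cap A^u_l=E\qquad\text{for all }k,l.
\end{equation}
A point of $A^u_k\setminus E$ tends to $E$ in the past, so its \emph{forward} orbit is dense.

Choose $r\geq1$ with $A^s_{-r}\cup A^u_{-r}\subset\Int N$. If $x\in A^u_k$ and $i\geq k+r$, then $f^{-i}(x)\in\Int N$. By continuity,
\begin{equation}\label{eq:local}
A^u_{k+r}\text{ contains a neighborhood of }A^u_k\text{ in }A^u_l,\qquad\text{for all }l\geq k.
\end{equation}
The same holds for $A^s$.

For a periodic point $p$, let $C^s_k(p)$ and $C^u_k(p)$ be the components of $A^s_k$ and $A^u_k$ that contain $p$. Set $X_k(p)=C^s_k(p)\cup C^u_k(p)$.

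\begin{lem}\label{lem:size}
There is $\delta>0$ such that $C^s_0(p)$ and $C^u_0(p)$ have diameter greater than $\delta$ for every periodic point $p$.
\end{lem}

\begin{proof}
By symmetry we treat $C^u_0(p)$. The set $A^s_0$ has empty interior, since its forward iterates converge uniformly to $E$, while every open set has arbitrarily large return times.

Let $B_j$ be closed disc neighborhoods shrinking to $p$. Let $n_j\geq0$ be least with $f^{n_j}(B_j)\not\subset\Int N$. Then $n_j\to\infty$. The component of $f^{n_j}(B_j)\cap N$ through $f^{n_j}(p)$ meets $\partial N$ and lies in $\bigcap_{0\leq i\leq n_j}f^i(N)$. A Hausdorff limit of these components is a continuum in $A^u_0$ joining the orbit of $p$ to $\partial N$. Applying a suitable large iterate of $f$, we find $l>0$ with $C^u_l(p)\not\subset A^u_0$.

By boundary bumping in $C^u_l(p)$ and \eqref{eq:local}, $C^u_0(p)$ is not contained in $A^u_{-r}$. By \eqref{eq:local} again, $A^u_0\setminus A^u_{-r}$ has positive distance from $E$. This distance does not depend on $p$.
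\end{proof}

The next lemma restricts the ways in which these sets can separate $S$.

\begin{lem}\label{lem:cell}
If $O$ is a nonempty open set with $\partial O\subset A^s_k\cup A^u_k$, then $\overline O$ meets every orbit of $f$ in $S$.
\end{lem}

\begin{proof}
Let $\Phi$ be the closure of $A^u_{k+2r}\setminus A^u_{k+r}$. By \eqref{eq:local} it misses $E$, so its points have dense forward orbits. By compactness, $\Phi\subset\bigcup_{i=0}^Mf^{-i}(O)$ for some $M$.

Fix a periodic point $p$ and a point $x\in C^u_0(p)\setminus E$, which exists by Lemma~\ref{lem:size}. For all large $n$ we have $f^n(x)\notin A^u_{k+r}$. Let $K$ be the component of $f^n(C^u_0(p))\setminus A^u_{k+r}$ containing $f^n(x)$. Its closure meets $A^u_{k+r}$ by boundary bumping, so $K$ meets $\Phi$ by \eqref{eq:local}. Hence $f^i(K)$ meets $O$ for some $0\leq i\leq M$.

The connected set $f^i(K)$ lies in $A^u_{n+i}\setminus A^u_k$. By \eqref{eq:nohom} it misses $\partial O$, so it lies in $O$. Thus $f^n(x)\in\bigcup_{i=0}^Mf^{-i}(O)$ for all large $n$. These points are dense, so $S=\bigcup_{i=0}^Mf^{-i}(\overline O)$.
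\end{proof}

\begin{lem}\label{lem:disjoint}
For every $k$, the continua $X_k(p)$ of distinct periodic points are disjoint, and $C^s_k(p)\cap C^u_k(p)=\{p\}$.
\end{lem}

\begin{proof}
Let $p,p'$ be periodic points, possibly equal, and let $g=f^d$ fix both. The continua $g^{-n}(C^u_k(p))=C^u_{k-dn}(p)$ decrease to a continuum in $E$, that is, to $\{p\}$. So all points of $C^u_k(p)$ converge to $p$ under $g^{-1}$. Likewise, all points of $C^s_k(p)$ converge to $p$ under $g$. Thus two stable continua of distinct periodic points are disjoint, as are two unstable ones, and $p$ is the only periodic point of $X_k(p)$.

It remains to exclude a nonperiodic point $x\in C^u_k(p)\cap C^s_k(p')$. Given such a point, the continua $C^u_{k+dn}(p)$ and $C^s_k(p')$ both contain $x,g(x),\dots,g^n(x)$. By \eqref{eq:nohom}, their intersection is totally disconnected. Let $Z$ be their union. The Mayer--Vietoris sequence in real \v{C}ech cohomology gives $\dim\check H^1(Z)\geq n$. The exact sequence
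\[
H^1(S)\to\check H^1(Z)\to H^2_c(S\setminus Z)
\]
then shows that $S\setminus Z$ has at least $n-b_1(S)$ components.

Fix a periodic orbit containing neither $p$ nor $p'$. It misses $Z$. For large $n$, it therefore misses the closure of some component of $S\setminus Z$. This contradicts Lemma~\ref{lem:cell}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:periods}}

The disjoint continua $X_k(p)$ arrange the periodic points in finitely many linear orders. We show that $f$ respects adjacency in these orders with boundedly many exceptions, as an interval exchange does.

Since $E$ is compact and totally disconnected, it is covered by the interiors of a finite family $\cD$ of disjoint closed discs of diameter less than $\delta$. Choose a second such family $\cD'$, so fine that for each $\Delta\in\cD'$, both $\Delta$ and $f(\Delta)$ lie in discs of $\cD$. Discard all discs that contain no periodic point.

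For a disc $\Delta$ of either family, the compact sets $A^s_1\cap\partial\Delta$ and $A^u_1\cap\partial\Delta$ are disjoint by \eqref{eq:nohom}. Choose finitely many disjoint closed arcs in $\partial\Delta$, labelled \emph{stable} or \emph{unstable}, so that the stable arcs cover the first set and the unstable arcs cover the second. A \emph{type} is a triple $(\Delta,I^s,I^u)$ consisting of a disc, one of its stable arcs, and one of its unstable arcs. Let $K$ and $K'$ be the numbers of types for $\cD$ and $\cD'$, and set $M=K'+4K^2$.

Let $Q$ be any finite invariant set. We show that at most $2M$ different periods occur in $Q$. As $M$ does not depend on $Q$, this proves the proposition.

\step1 Call a pair of distinct points $\{p,p'\}\subset Q$ \emph{close} if some path in a disc of $\cD'$ joins them and misses $X_1(q)$ for all $q\in Q\setminus\{p,p'\}$. We show that there are at least $|Q|-K'$ close pairs.

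For $\Delta\in\cD'$ and $q\in Q\cap\Delta$, let $Z_q$ be the component of $X_1(q)\cap\Delta$ containing $q$. By Lemma~\ref{lem:size} and boundary bumping, it meets a stable arc and an unstable arc. Fix a type $(\Delta,I^s,I^u)$. Let $Q'$ be the set of $q\in Q\cap\Delta$ for which $Z_q$ meets both $I^s$ and $I^u$. It suffices to show that any two points $p,p'\in Q'$ are joined by a chain of close pairs, since the graph of close pairs then has at most $K'$ components.

Let $I$ be a shortest subarc of $I^s$ joining $Z_p$ to $Z_{p'}$. We argue by induction on its length, which takes finitely many values. Suppose that $\{p,p'\}$ is not close. Then the compact set $\Delta\cap\bigcup_{q\neq p,p'}X_1(q)$ separates $p$ from $p'$ in $\Delta$. By the Phragm\'en--Brouwer property of the disc, one of its components $Z$ already separates them. By Lemma~\ref{lem:disjoint}, $Z$ is a component of $X_1(q)\cap\Delta$ for a single $q$.

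The set $Z_p\cup I\cup Z_{p'}$ is connected, so $Z$ meets the interior of $I$. Similarly $Z$ meets $I^u$. Thus $Z$ meets both $C^s_1(q)$ and $C^u_1(q)$. Being connected, it contains their only common point $q$. So $Z=Z_q$ and $q\in Q'$. The pairs $p,q$ and $q,p'$ have shorter arcs than $I$, which completes the induction.

\step2 We construct a graph $\cL$ with vertex set $Q$, whose components are paths, such that $f$ maps at least $|Q|-M$ edges to edges.

For each close pair $\{p,p'\}$, fix a path $\gamma$ as in the definition. We have $X_0(q)\subset X_1(q)$ and $X_0(f(q))\subset f(X_1(q))$. So each of $\gamma$ and $f(\gamma)$ lies in a disc of $\cD$, and meets $X_0(q)$, for $q\in Q$, only if $q$ is one of its endpoints.

For $q\in Q$, let $\Delta\in\cD$ contain $q$. The component of $X_0(q)\cap\Delta$ through $q$ meets a stable and an unstable arc. In a small connected neighborhood of this component, choose a simple arc $\alpha_q$ through $q$ that joins a stable arc to an unstable arc and meets $\partial\Delta$ only at its ends. Take the neighborhoods so small that the chords $\alpha_q$ are disjoint, and that each of the finitely many paths $\gamma$, $f(\gamma)$ meets only the chords of its own endpoints.

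Each chord has a type, and the chords of one type are parallel, hence linearly ordered. Join $q$ and $q'$ in $\cL$ if their chords are consecutive in one of these orders. Call $q$ \emph{extreme} if its chord is first or last. There are at most $2K$ extreme points.

Suppose that $q$ is not extreme and has type $(\Delta,I^s,I^u)$. The chords of its two neighbors, with subarcs of $I^s$ and $I^u$, bound a rectangle. Any chord in this rectangle has the same type, so the rectangle contains only these three chords. Consequently, if a path in $\Delta$ joins $q$ to another point $q'\in Q$ and meets no chord except $\alpha_q$ and $\alpha_{q'}$, then $q'$ is a neighbor of $q$.

So for a close pair $e$, both $e$ and $f(e)$ are edges of $\cL$, unless one of them consists of two extreme points. This excludes at most $2\binom{2K}{2}\leq4K^2$ pairs, and Step 1 gives the claimed count.

\step3 We count the periods. Suppose that $\cL$ has $c$ components, hence $|Q|-c$ edges. Call an edge \emph{bad} if its image is not an edge, and let $b$ be the number of bad edges. Step 2 gives $b+c\leq M$.

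Let $\cL_\infty$ be the $f$-invariant graph on $Q$ formed by the edges all of whose iterates are edges of $\cL$. Every other edge of $\cL$ has a bad iterate, so it joins the same two orbits as a bad edge. Collapse each orbit in $Q$ to a vertex, and merge multiple edges. The image of $\cL$ has at most $c$ components, and the image of $\cL_\infty$ is obtained from it by deleting at most $b$ edges. Hence the components of $\cL_\infty$ fall into at most $M$ orbits under $f$.

Each component of $\cL_\infty$ is a path, possibly a single vertex. The first iterate of $f$ that preserves it acts as the identity or as the reflection. So each orbit of components carries at most two periods, and at most $2M$ periods occur in $Q$. \qed

\section{Invariant sets from low-action holomorphic curves}\label{sec:curves}

In this section $c$ denotes a stable constant, which may change from line to line.

\subsection{Flow box coordinates}

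Given $(a_0,y)\in\bR\times Y$, identify $\ker\lambda_y$ unitarily with $\mathbb C^n$. Use the coordinates
\[
x=(z,w)=(a+it,w)\longmapsto\big(a_0+a,\ \varphi^t(\exp_yw)\big).
\]
For a stable $r_0>0$, independent of $(a_0,y)$, this is a chart on $\{|x|\leq r_0\}$ in which $\omega$ and $J$ have $C^1$ norm at most $c$. Regard the coordinates as functions on the part of a curve $u$ that lies in the chart. Compute norms and Laplacians in any conformal metric on $C$. We use three facts.
\begin{enumerate}[(F1)]
\item The form $\omega$ is the pullback of a closed form on the $w$-ball, and
\[
c^{-1}|dw|^2\,d\mathrm{vol}\leq u^*\omega\leq c\,|dw|^2\,d\mathrm{vol}.
\]
\item Modulo the real one-forms $dw_j$, we have $da\circ J\equiv-dt$, $dt\circ J\equiv da$ and $dw_j\circ J\equiv0$.
\item After shrinking $r_0$, we have $\Delta|x|^2\geq|dx|^2$.
\end{enumerate}
The first two hold because $\partial_a$ and $\partial_t=J\partial_a$ span $\ker\omega$, and $J$ is $\omega$-compatible on $\ker\lambda$. The third holds because $J$ is standard at $x=0$, so that $\Delta|x|^2=(2+O(|x|))\,|dx|^2$. Set $r_1=r_0/100$.

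\subsection{The local estimate and its consequence}

\begin{prop}\label{prop:hit}
For each $\delta\in(0,r_1]$ there is a stable $\kappa>0$ with the following property. Let $u$ be a curve through the origin of a chart as above. Let $|a_1|,|t_1|\leq r_1$ and $0<\rho\leq r_1$. If $\cA(u)\leq\kappa\rho^2$, then $u(C)$ meets the set
\[
\{a=a_1,\ |t-t_1|\leq\delta,\ |w|\leq\rho\}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take $\rho=\delta$ and $\hbar=\kappa\delta^2$. By Proposition~\ref{prop:hit}, $\varphi^t(L_a)$ lies within $c\delta$ of $L_b$ whenever $|a-b|,|t|\leq r_1$. Apply this $\lceil1/r_1\rceil$ times, using that $\varphi^t$ is uniformly Lipschitz for $|t|\leq1$. We get the same statement for $|a-b|,|t|\leq1$, with a larger $c$ that is still independent of $\delta$. In particular all level sets are nonempty. Exchanging $a$ with $b$ and $t$ with $-t$ shows that $L_b$ lies within $c\delta$ of $\varphi^t(L_a)$. Now choose $\delta$ with $c\delta\leq\epsilon$.
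\end{proof}

\subsection{Proof of the local estimate}

Let $\zeta\in C$ be a point that maps to the origin.

\step1 We introduce a Green's function. Choose a regular value $r\in(r_0/2,r_0)$ of $|x|$ on $C$. Let $\Omega$ be the component of $\{|x|\leq r\}$ containing $\zeta$. It is a compact surface since $u$ is proper. Its boundary is nonempty by (F3), since $u$ is nonconstant. Let $G\geq0$ be its Dirichlet Green's function with pole at $\zeta$. There is a probability measure $\nu$ on $\partial\Omega$ such that, for all smooth $v$ on $\Omega$,
\begin{equation}\label{eq:green}
\int_\Omega G\,\Delta v=\int_{\partial\Omega}v\,d\nu-v(\zeta).
\end{equation}
Taking $v=|x|^2$ and using (F3) gives
\begin{equation}\label{eq:mass}
\int_\Omega G\,|dx|^2\leq r_0^2.
\end{equation}
This weighted bound replaces the local area bound of \cite{CGP}.

\step2 Following \cite{To97}, we show that
\begin{equation}\label{eq:wente}
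\int_\Omega G\,|dw|^2\leq c\,\cA(u).
\end{equation}
For a regular value $s>0$ of $G$, set $\Omega_s=\{G\geq s\}$. Then $\int_{\partial\Omega_s}|dG|=1$. On the $w$-ball, $\omega$ is exact, and a loop of length $\ell$ bounds a cone on which $\omega$ has integral at most $c\ell^2$. Apply this to the image of each boundary circle of $\Omega_s$. The sum of the squares of the lengths is at most the square of their sum, so the number of circles does not matter. By (F1), Stokes' theorem and the Cauchy--Schwarz inequality,
\[
\int_{\Omega_s}|dw|^2\leq c\Big(\int_{\partial\Omega_s}|dw|\Big)^2\leq c\int_{\partial\Omega_s}\frac{|dw|^2}{|dG|}.
\]
Integrate over $s\in(0,\infty)$. The left side gives $\int_\Omega G|dw|^2$. By the coarea formula, the right side gives at most $c\int_\Omega|dw|^2\leq c\,\cA(u)$.

\step3 We build a test function. Let $\Gamma$ be the segment $\{a=a_1,\ |t-t_1|\leq\delta\}$ in the $z$-plane. It lies in $\{|z|\leq3r_1\}$. Suppose that $u(C)$ misses $\Gamma\times\{|w|\leq\rho\}$. Fix a smooth probability density $b$ supported in $[-\delta,\delta]$, and set
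\[
g(z)=\int\log\frac{6r_1}{|z-a_1-i(t_1+s)|}\,b(s)\,ds.
\]
The function $g$ is harmonic off $\Gamma$. We have $g(0)\geq\log2$, and $g\leq0$ for $|z|\geq9r_1$.

On $\{|z|\leq r_0\}\setminus\Gamma$, the derivatives of $g$ of order at most two are bounded by a constant $c_\delta$. Indeed, $t$-derivatives fall on $b$. The functions $g_a$ and $g_{at}$ are, up to a constant factor and sign, Poisson integrals of $b$ and $b'$. Finally, $g_{aa}=-g_{tt}$.

Fix a smooth $\chi\geq0$, supported in the unit ball of $\mathbb C^n$, with $\chi(0)=1$. Set
\[
v=\chi(w/\rho)\,g(z).
\]
By our assumption, $v$ is smooth on $\Omega$. We have $v(\zeta)\geq\log2$. On $\partial\Omega$ we have $v\leq0$, since there either $|w|\geq\rho$ or $|z|\geq9r_1$.

\step4 We estimate $\Delta v$. By (F2), in the chart,
\[
dv\circ J=\chi(w/\rho)\,(g_t\,da-g_a\,dt)+\sum_jh_j\,dw_j,
\]
where $|\partial_zh_j|\leq c_\delta\rho^{-1}$ and $|\partial_wh_j|\leq c_\delta\rho^{-2}$, with $c_\delta$ stable. On the curve, $\Delta v\,d\mathrm{vol}=-u^*d(dv\circ J)$. The $da\wedge dt$ term vanishes because $g$ is harmonic. Hence
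\[
|\Delta v|\leq c_\delta\big(\rho^{-1}|dx|\,|dw|+\rho^{-2}|dw|^2\big).
\]
Insert this in \eqref{eq:green}. By \eqref{eq:mass}, \eqref{eq:wente} and the Cauchy--Schwarz inequality,
\[
\log2\leq\int_\Omega G\,|\Delta v|\leq c_\delta\Big(\frac{\sqrt{\cA(u)}}{\rho}+\frac{\cA(u)}{\rho^2}\Big)\leq c_\delta(\sqrt\kappa+\kappa).
\]
This is false for small $\kappa$, which proves Proposition~\ref{prop:hit}. \qed

\begin{thebibliography}{99}

\bibitem{AS26} H. Alizadeh and E. Shelukhin, \emph{Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms}, arXiv:2610.12279.

\bibitem{BEM15} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{CR} R. Cardona and A. Rechtman, \emph{Periodic orbits and Birkhoff sections of stable Hamiltonian structures}, arXiv:2206.14732.

\bibitem{CV15} K. Cieliebak and E. Volkov, \emph{First steps in stable Hamiltonian topology}, J. Eur. Math. Soc. 17 (2015).

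\bibitem{CGHR15} D. Cristofaro-Gardiner, M. Hutchings and V. G. B. Ramos, \emph{The asymptotics of ECH capacities}, Invent. Math. 199 (2015).

\bibitem{CGP} D. Cristofaro-Gardiner and R. Prasad, \emph{Low-action holomorphic curves and invariant sets}, arXiv:2401.14445.

\bibitem{Da86} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FH23} J. W. Fish and H. Hofer, \emph{Feral curves and minimal sets}, Ann. of Math. 197 (2023).

\bibitem{Fr99} J. Franks, \emph{The Conley index and non-existence of minimal homeomorphisms}, Illinois J. Math. 43 (1999).

\bibitem{FR00} J. Franks and D. Richeson, \emph{Shift equivalence and the Conley index}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{GG14} V. L. Ginzburg and B. Z. G\"urel, \emph{Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms}, Duke Math. J. 163 (2014).

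\bibitem{GLP25} P.-A. Guih\'eneuf, P. Le Calvez and A. Passeggi, \emph{Area preserving homeomorphisms of surfaces with rational rotational direction}, Ann. H. Lebesgue 8 (2025).

\bibitem{Ha92} M. Handel, \emph{There are no minimal homeomorphisms of the multipunctured plane}, Ergodic Theory Dynam. Systems 12 (1992).

\bibitem{LC06} P. Le Calvez, \emph{Periodic orbits of Hamiltonian homeomorphisms of surfaces}, Duke Math. J. 133 (2006).

\bibitem{LC22} P. Le Calvez, \emph{Conservative surface homeomorphisms with finitely many periodic points}, J. Fixed Point Theory Appl. 24 (2022), arXiv:2008.00306.

\bibitem{LCS} P. Le Calvez and M. Sambarino, \emph{Homoclinic orbits for area preserving diffeomorphisms}, arXiv:1912.06792.

\bibitem{LCY97} P. Le Calvez and J.-C. Yoccoz, \emph{Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe}, Ann. of Math. 146 (1997).

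\bibitem{MS17} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem{Pr} R. Prasad, \emph{High-dimensional families of holomorphic curves and three-dimensional energy surfaces}, Ann. of Math., \url{https://annals.math.princeton.edu/articles/22228}.

\bibitem{Sa06} J. M. Salazar, \emph{Instability property of homeomorphisms on surfaces}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{To97} P. Topping, \emph{The optimal constant in Wente's $L^\infty$ estimate}, Comment. Math. Helv. 72 (1997).

\end{thebibliography}

\end{document}
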